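\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{graph}

\begin{document}

\title[Singularities modelled on quadratic cones]{Singularities of mean curvature flow modelled on quadratic cones}
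\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first singularities of closed embedded mean curvature flows in $\R^{n+1}$ at which a tangent flow is a quadratic minimal cone of multiplicity one. We assume no symmetry and no bound on the mean curvature or the Morse index. If the cone is area-minimizing, then either the curvature blows up faster than every power of $T-t$, or the singularity has the rate and the profile of the $k$-th solution of Vel\'azquez for some integer $k\ge2$. In the second case the singularity is isolated in space-time, and the mean curvature stays bounded if and only if $k\ge 3$. For $3\le n\le 6$ only the first case can occur.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed manifold. A family of embeddings $\mathbf x(\cdot,t):M\to\R^{n+1}$, $0\le t<T$, with images $M_t$, moves by mean curvature if
\begin{equation}
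\partial_t\mathbf x=-H\nu ,
\end{equation}
where $\nu$ is a unit normal and $H=\dv\nu$. At the first singular time $T$ the second fundamental form $A$ becomes unbounded. The extension problem asks whether the same is true of $H$.

For $n=2$ the answer is yes, by Li and Wang \cite{LW}. For $n\ge7$ it is no, and the counterexamples come from the quadratic cones
\[
\bC_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}: q|x'|^2=p|x''|^2\},\qquad p,q\ge1,\quad n=p+q+1 .
\]
These cones are minimal. They are unstable for $3\le n\le6$, and area-minimizing for $n\ge7$ except for $\bC_{1,5}$ and $\bC_{5,1}$. For $n\ge 7$ put
\[
\gamma=-\tfrac{n-2}{2}+\sqrt{\tfrac{(n-2)^2}{4}-(n-1)}\ \in[-2,-1).
\]
Each side of a minimizing quadratic cone is foliated by the dilates of a smooth minimal hypersurface \cite{HS}. We denote these two hypersurfaces by $S_\pm$, scaled so that $S_\pm$ is asymptotic to the normal graph of $\pm|x|^\gamma$.

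For each integer $k\ge2$, Vel\'azquez \cite{Vel} constructed symmetric flows which pinch off to $\bC_{p,p}$, $p\ge3$, through a neck of size $(T-t)^{k/(1-\gamma)}$. Guo and \v{S}e\v{s}um \cite{GS} found that $H$ blows up on such flows when $k=2$. Stolarski \cite{St1} proved that it stays bounded for suitable larger $k$, and Angenent, Daskalopoulos and \v{S}e\v{s}um \cite{ADS} continued symmetric examples in $\R^8$ past time $T$. Further examples are in \cite{Liu,Hua}. In the remaining dimensions there is the following conjecture, which is closely related to Ilmanen's conjecture \cite{Il26} that tangent flows are smooth for $n\le6$.

\begin{conjecture}[{\cite[Conjecture 1.1]{Han}}]\label{conj}
If $3\le n\le6$, then $H$ is unbounded as $t\to T$.
\end{conjecture}

Han \cite{Han} treated flows for which both $H$ and the Morse index of $\Delta+|A|^2$ are bounded. He showed that their tangent flows are stable cones of multiplicity one, which gives Conjecture \ref{conj} under an index bound. Assuming only that $H$ is bounded, Stolarski \cite{St2} showed that tangent flows are minimal cones, and that at a minimizing quadratic cone a dilate of $S_\pm$ appears along some sequence of rescalings. Fang and Han \cite{FH} proved that quadratic tangent flows are unique for $n\ge7$, with no bound on $H$.

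These results do not determine how fast a general singularity forms, when $H$ stays bounded, or what happens after time $T$. Nor do they restrict unstable cones once the index bound is dropped. We address these questions for quadratic cones. We say that a singularity at $(x_0,T)$ has \emph{infinite order} if
\[
\lim_{t\nearrow T}\ (T-t)^L\sup_{M_t\cap B_{\sqrt{T-t}}(x_0)}|A|=\infty\qquad\text{for every }L>0 .
\]
For $t\ge T$ we let $M_t$ be any continuation of the flow as a unit-regular integral Brakke flow. Such continuations exist \cite{Il94,SW}.

\begin{theorem}[Main theorem]\label{main}
Let $\mathbf x:M^n\times[0,T)\to\R^{n+1}$ be a closed smooth embedded mean curvature flow. Suppose that one tangent flow at $(x_0,T)$ is $\bC_{p,q}$ with multiplicity one.

\smallskip\noindent
{\rm(I)} Suppose that $\bC_{p,q}$ is area-minimizing and that the singularity does not have infinite order. Then there are an integer $k\ge2$, numbers $c\ne0$ and $r_0>0$, and a polynomial curve $b(t)$ with $b(T)=x_0$, such that the following holds. Put
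\[
\lambda(t)=|c(t-T)^k|^{1/(1-\gamma)},
\]
and let $S=S_\pm$ according to the sign of $c(t-T)^k$.
\begin{enumerate}
\item The point $(x_0,T)$ is an isolated singular point in space-time.
\item As $t\to T$ from either side, $\lambda(t)^{-1}(M_t-b(t))$ converges locally smoothly to $S$, and
\[
\lambda(t)\sup_{M_t\cap B_{r_0}(x_0)}|A|\to\max_S|A| .
\]
\item As $t\to T$ from either side,
\[
\sup_{M_t\cap B_{r_0}(x_0)}|H|=\Big(\max_S|x\cdot\nu|+o(1)\Big)|\lambda'(t)|+O(1).
\]
In particular, $H$ is bounded near $(x_0,T)$ if and only if $k\ge3$.
\item For $t\neq T$ near $T$, the operator $\Delta+|A|^2$ has index zero on $M_t\cap B_{r_0}(x_0)$.
\end{enumerate}

\smallskip\noindent
{\rm(II)} Suppose that $3\le n\le6$. Then the singularity has infinite order, and
\[
\operatorname{index}(M_t)/|\log(T-t)|\to\infty\qquad\text{as }t\nearrow T .
\]
\end{theorem}

Thus Vel\'azquez's rates are the only polynomial rates, with or without symmetry. At the Simons cone in $\R^8$ they are $|A|\sim|T-t|^{-k/3}$. If $k$ is even, the neck reopens on the same side of the cone. If $k$ is odd, the flow performs the surgery which exchanges $\mathbb S^p\times\R^{q+1}$ and $\R^{p+1}\times\mathbb S^q$.

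\begin{remark}
Theorem \ref{main} does not settle Conjecture \ref{conj}. We do not exclude singularities of infinite order. We also say nothing about $\bC_{1,5}$, about non-quadratic cones, or about higher multiplicity.
\end{remark}

In the next statement the index bound of \cite{Han} is a conclusion.

\begin{corollary}\label{cor}
Let $T$ be the first singular time, and suppose that $\max_{M_t}|A|\le(T-t)^{-L}$ for some $L$ along a sequence $t\nearrow T$. Suppose that each singular point at time $T$ has a tangent flow which is a multiplicity one quadratic cone not congruent to $\bC_{1,5}$. Then $n\ge7$, and there are finitely many singular points at time $T$. For some $\delta>0$, the flow is smooth on $(T,T+\delta)$, and its Morse index is bounded for $0<|t-T|<\delta$.
\end{corollary}

For the supercritical semilinear heat equation, analogues of (I) and (II) are due to Mizoguchi \cite{Miz} and to Matano and Merle \cite{MM}. They concern radial solutions and rely on intersection numbers. Without symmetry there is a new difficulty: the mode which determines the neck may be hidden behind arbitrarily many larger ones. We absorb the larger modes into approximate flows with a moving conical singularity. These are parabolic versions of the surfaces of Caffarelli, Hardt and Simon \cite{CHS}.

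We must then show that the distance to such a model does not concentrate at the vertex. For minimizing cones we use barriers built from $S_\pm$, an idea of Edelen and Sz\'ekelyhidi \cite{ESz}. For unstable cones there are no such barriers. We use an energy estimate and a rigidity theorem for stationary varifolds, proved by reflection as in \cite{SS,Maz}. Rigidity of this kind plays a similar role for stable cones in \cite{FH}.

The main point in (II) is a sign. On an unstable cone the linearized flow has no preferred boundary condition at the vertex. We show that linear limits of the nonlinear flow dissipate energy there. A Pohozaev identity shows that the vertex contributes negatively to the area. Together these facts give a monotonicity formula of Almgren--Weiss type which excludes every polynomial rate.

\medskip\noindent
\textbf{Structure of this paper:} Section \ref{sec2} collects facts about the cones, the linearized flow and Brakke flows. Section \ref{sec3} constructs the singular models and proves the estimates near the vertex. Section \ref{sec4} expands the flow to all orders, describes the neck, and proves Theorem \ref{main} and Corollary \ref{cor}. Two auxiliary lemmas are proved in Appendix \ref{secA}.

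\section{Preliminaries}\label{sec2}

We move $(x_0,T)$ to the origin and write $\bC=\bC_{p,q}$. We refer to the minimizing case as (M) and to the case $3\le n\le6$ as (U). In case (U) only times $t<0$ are considered. Put
\[
r=|x|,\quad \rho=\max\{r,|t|^{1/2}\},\quad Q_s=\{\rho<s\},\quad |u|_m=\sum_{l+2j\le m}r^{l+2j}|\nabla^l\partial_t^ju| .
\]
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\approx b$ if also $b\lesssim a$. The normal velocity of a family of hypersurfaces is $V$, so that mean curvature flow is the equation $V+H=0$.

\subsection{Quadratic cones}

Let $\Gamma$ be the link of $\bC$. A generic great circle meets $\Gamma$ at most four times, and an open set of great circles misses it. By Crofton's formula, the density $\Theta$ of $\bC$ is less than $2$. The Jacobi operator is
\[
J=\partial_r^2+\tfrac{n-1}{r}\partial_r+r^{-2}(\Delta_\Gamma+n-1).
\]
The eigenvalues of $-(\Delta_\Gamma+n-1)$ are
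\[
(n-1)\big(i(i+p-1)/p+l(l+q-1)/q-1\big),\qquad i,l\ge0 .
\]
List the distinct ones as $\mu_0<\mu_1<\cdots$, and let $\gamma_j$ be the larger root of $\gamma_j(\gamma_j+n-2)=\mu_j$ when the roots are real. Then $\gamma_1=0$, and the Jacobi fields of this degree come from translations. Next $\gamma_2=1$, and the Jacobi fields of this degree come from rotations. For $j\ge3$ we have $\gamma_j>1$.

The eigenfunctions for $\mu_0=-(n-1)$ are the constants. In case (M), $\gamma_0=\gamma>-\frac{n-2}2$. In case (U) the two roots are $-\frac{n-2}{2}\pm i\omega$ with $\omega>0$. We fix
\[
\eps=\tfrac12\min\{\gamma_3-1,1\},\qquad
\beta=\gamma\ \text{ in case (M)},\qquad \beta=-\tfrac{n-2}{2}-\tfrac\eps4\ \text{ in case (U)}.
\]

In case (M) we use the following facts; see \cite{HS} and \cite[Section 2]{ES}. The hypersurfaces $S_\pm$ are connected, invariant under $O(p+1)\times O(q+1)$, and transverse to the radial vector field. Outside a compact set they are graphs of $\pm r^\gamma+O(r^{\gamma-\delta})$ for some $\delta>0$. The leaves $S_a=|a|^{1/(1-\gamma)}S_{\operatorname{sign}a}$, together with $S_0=\bC$, foliate $\R^{n+1}$. Define the continuous function $\fa$ by $\fa=a$ on $S_a$. By homogeneity,
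\[
|\fa(x)|\approx r^{-\gamma}\dist(x,\bC).
\]
On $S=S_\pm$ we let $\nu$ point away from $\bC$ and put $Z=x\cdot\nu$. Then $Z\approx r^\gamma$ and $J_SZ=0$, where $J_S=\Delta_S+|A|^2$.

\begin{lemma}\label{super}
Assume {\rm(M)}. There is a function $f$ on $S$ with $J_S(Zf)=Zr^{\eps-2}$ and $|f|_2\lesssim r^\eps$. For every small $\eta>0$ there is a function $Y\approx r^{\gamma-\eta}$ on $S$ with $|Y|_2\lesssim Y$ and $J_SY\le-c_\eta r^{-2}Y$, where $c_\eta>0$.
\end{lemma}

\begin{proof}
We have $J_S(Zf)=Z^{-1}\dv(Z^2\nabla f)$. For $\sigma\in\{0,\eps\}$, integrate the equation $\dv(Z^2\nabla f_\sigma)=Z^2r^{\sigma-2}$ along the profile curve, starting from the axis. At infinity this gives
\[
|\nabla f_\sigma|=\frac{1+O(r^{-\delta})}{n-2+2\gamma+\sigma}\,r^{\sigma-1}.
\]
Take $f=f_\eps$ and $Y=Ze^{-\eta'f_0}$ with $\eta'=(n-2+2\gamma)\eta$. Then $J_SY=Y(-\eta'r^{-2}+\eta'^2|\nabla f_0|^2)$.
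\end{proof}

In case (U) the following lemma takes the place of the foliation. Its proof is in Appendix \ref{secA}.

\begin{lemma}\label{rigid}
Assume {\rm(U)}. Let $K$ be a stationary integral $n$-varifold in $\R^{n+1}$ with no boundary mod $2$. Suppose that outside a compact set $K$ is a multiplicity one graph of a function $u$ over $\bC$, with $|u|_2\lesssim r^\beta$. Then $K=\bC$.
\end{lemma}

\subsection{The linearized flow}

Put $j_0=0$ in case (M) and $j_0=1$ in case (U). Let $\Pi$ be the projection in $L^2(\Gamma)$ onto the eigenspaces with $j\ge j_0$. Thus $\Pi$ is the identity in case (M), and it subtracts the mean over $\Gamma$ in case (U).

For $j\ge j_0$ and $k\ge0$, let $P_{j,k}=t^k+\cdots$ be the homogeneous polynomial of degree $k$ in $(t,r^2)$ which solves the radial heat equation in dimension $n+2\gamma_j$. If $\varphi$ is an eigenfunction for $\mu_j$, then $r^{\gamma_j}P_{j,k}\varphi$ solves $\partial_th=Jh$. We assign to it the degree $\gamma_j+2k$, and we call finite sums of such functions \emph{caloric polynomials}. Their degrees form a discrete set $\cD$. Those of degree one are exactly the rotation fields, since $\gamma+2k\ne1$ in case (M). We write $P_k=P_{0,k}$.

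\begin{lemma}\label{taylor}
Let $2-n-\gamma_{j_0}<\alpha<\gamma_{j_0}$, and let $D>\alpha$, $D\notin\cD$. Suppose that $v=\Pi v$ is smooth away from the vertex and satisfies
\[
|v|\le r^\alpha,\qquad|\partial_tv-Jv|\le r^{\alpha-2}\rho^{D-\alpha}\qquad\text{in }Q_1 .
\]
Then there is a caloric polynomial $h$, with terms of degree less than $D$, such that $|v-h|\le C(\bC,\alpha,D)\,r^\alpha\rho^{D-\alpha}$ in $Q_{1/2}$. The same holds with all regions restricted to $t<0$.
\end{lemma}

The proof is in Appendix \ref{secA}.

\subsection{Mean curvature flow}

We identify a Brakke flow with its space-time support when no confusion can arise. We use the following standard facts about unit-regular integral Brakke flows.

\begin{itemize}
\item[(F1)] A sequence with bounded area ratios has a subsequence converging to a flow of the same kind. The supports converge locally in the Hausdorff sense, and $\iint H^2$ is lower semicontinuous. The convergence is smooth where the limit is smooth with multiplicity one \cite{Il94,Wh05,SW}. Almost every slice of a limit of smooth embedded flows has no boundary mod $2$ \cite{Wh09}.
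\item[(F2)] The flow cannot touch for the first time, from below, an interior point of a smooth family of hypersurfaces with $V+H>0$ for the upward normal \cite{HW}.
\item[(F3)] If the flow lies on one side of a smooth flow and touches it at a point of density less than $2$, then the two agree in a backward neighborhood of that point \cite[Theorem 3.4]{CHHW}.
\end{itemize}

By Huisken's monotonicity formula \cite{Hui}, our flow has bounded area ratios. Its Gaussian density ratios at points and scales tending to $0$ are at most $\Theta+o(1)$. So every limit flow at the origin has entropy at most $\Theta<2$.

We select scales by a version of P\'olya's peak lemma.

\begin{lemma}\label{peak}
Let $E:(0,s_0]\to[0,1]$, and suppose $a=\liminf_{s\to0}\log E(s)/\log s<\infty$. There are $s_i\to0$ and $\delta_i\to0$ such that $E(s_i)=s_i^{a+o(1)}$ and
\[
E(\sigma s_i)\le2\sigma^a\max\{\sigma,\sigma^{-1}\}^{\delta_i}E(s_i)\qquad\text{for }0<\sigma\le s_0/s_i .
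\]
If $s^{-a}E(s)$ is unbounded, we may also require $s_i^{-a}E(s_i)\to\infty$.
\end{lemma}

\begin{proof}
Let $f(\tau)=\log E(e^{-\tau})+a\tau$, so that $\limsup_{\tau\to\infty}f/\tau=0$. Choose $\tau_i'\to\infty$ and $\delta_i\to0$ with $f(\tau_i')\ge-\delta_i^2\tau_i'$ and $f(\tau)\le\delta_i^2\max\{\tau,\tau_i'\}$ for all $\tau$. If $f$ is unbounded above, arrange also that $f(\tau_i')\to\infty$. Choose $\tau_i$ at which $f(\tau)-\delta_i|\tau-\tau_i'|$ is at least $f(\tau_i')$ and within $\log2$ of its supremum. Then $\tau_i/\tau_i'\to1$, and $s_i=e^{-\tau_i}$ has the required properties.
\end{proof}

\section{Singular models and estimates near the vertex}\label{sec3}

\subsection{Singular models}

By a \emph{term} we mean a function $t^jr^\alpha(\log r)^l\varphi$ on $\bC$, with integers $j,l\ge0$, a real number $\alpha\ge1+2\eps$, and $\varphi\in C^\infty(\Gamma)$. Its degree is $\alpha+2j$.

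\begin{definition}
A \emph{model} is a family
\[
N_t=b(t)+e^{B(t)}\gr_{\bC}U(\cdot,t),
\]
defined near the origin, where $U$ is a finite sum of terms, and $b(t)\in\R^{n+1}$ and $B(t)\in\mathfrak{so}(n+1)$ are polynomials vanishing at $t=0$. Its \emph{defect} $e$ is the quantity $V+H$ of $N_t$, regarded as a function on $\bC$.
\end{definition}

The mean curvature of a graph over $\bC$ is $r^{-1}$ times a smooth function of $x/r$, $U/r$, $\nabla U$ and $r\nabla^2U$. Hence
\begin{equation}\label{lin}
e=(\partial_t-J)U+(b'+B'x)\cdot\nu+\cdots,
\end{equation}
where the dots are at least quadratic in $(U,b,B)$. By Taylor's formula, $r^2e$ has an asymptotic expansion in terms, with finitely many below any given degree. Each additional factor in a product raises the degree by at least $2\eps$. The lowest degree which occurs is the \emph{order} of the model. If the order exceeds $D$, then
\begin{equation}\label{defect}
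|\partial_t^j\nabla^le|\lesssim \rho^{D-1-\eps-2j}\,r^{\eps-1-l}.
\end{equation}

Extend each coefficient $\varphi\nu$ of $U\nu$ smoothly from $\Gamma$ to the unit sphere. This extends $U\nu$ to a vector field $\tilde U$. The map
\[
\Phi_t(x)=b(t)+e^{B(t)}(x+\tilde U(x,t))
\]
is a $C^1$ diffeomorphism near the origin, is smooth for $x\ne0$, and takes $\bC$ to $N_t$. We call $\Phi_t^{-1}(M_t)$ the \emph{flattened flow}. We say that the model \emph{approximates to degree $d$} if, near the origin,
\begin{equation}\label{approx}
\dist(x,\bC)\lesssim r^\beta\rho^{d-\beta}\qquad\text{on the flattened flow.}
\end{equation}
This property passes to any other model with $|\Phi'-\Phi|\lesssim\rho^d$. Indeed, points move by $O(\rho^d)$. If $r\ge\rho^d$, the new radius is $O(r)$, and $\beta<0$. If $r\le\rho^d$, the new distance is $O(\rho^d)$.

\begin{lemma}\label{models}
Let $N$ be a model of order greater than $d>1$.
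\begin{enumerate}
\item By adding to $U$ terms of degree greater than $d$, the order can be made arbitrarily large.
\item Let $h$ be a caloric polynomial of degree $d$ with mean zero over $\Gamma$. There is a model $N'$ of order greater than $d$, with $|\Phi'-\Phi|\lesssim\rho^d$, such that on each region $\{r\ge\eta\rho\}$ the hypersurface $\Phi_t^{-1}(N_t')$ is the graph of $h+O(\rho^{d+\delta})$, for some $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $\sigma=\log r$, we have $J(r^\alpha g)=r^{\alpha-2}L g$, where
\[
L=\partial_\sigma^2+(2\alpha+n-2)\partial_\sigma+\alpha(\alpha+n-2)+\Delta_\Gamma+n-1 .
\]
The operator $L$ is surjective on polynomials in $\sigma$ with coefficients in $C^\infty(\Gamma)$. By induction on the power of $t$, for each term $f$ the equation $(\partial_t-J)v=r^{-2}f$ is solved by a sum of terms of the same degree. By \eqref{lin}, we can remove the terms of the defect one degree at a time.

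(2) Write $h=t^k\,b_0\cdot\nu+t^{l}\,B_0x\cdot\nu+h_1$, where $k,l\ge1$ and $h_1$ is a sum of terms. Add $t^kb_0$ to $b$, $t^lB_0$ to $B$, and $h_1$ to $U$. By \eqref{lin}, the defect changes by $(\partial_t-J)h=0$ and by contributions of degree greater than $d$.
\end{proof}

For a function of $(x,t)$ or $(x,t,\nu)$, we write $O_*(r^a)$ if it is $O(r^a)$ together with all its derivatives by $r\nabla_x$, $\partial_t$ and $\partial_\nu$. We have $D\Phi=e^{B}(I+O_*(r^\eps))$ and $\partial_t\Phi=b'+O_*(r)$. So in flattened coordinates mean curvature flow reads
\begin{equation}\label{flat}
V+H=\cR,\qquad \cR=\langle\mathcal A(x,t,\nu),A\rangle+\mathcal B(x,t,\nu),
\end{equation}
with $\mathcal A=O_*(r^\eps)$ and $\mathcal B=O_*(r^{\eps-1})$. For an arbitrary family of hypersurfaces, $V+H-\cR$ is $1+O_*(r^\eps)$ times the quantity $V+H$ of its image under $\Phi_t$. In particular $\cR=-(1+O_*(r^\eps))e$ on $\bC$. On a graph over $\bC$ with $|u|_2/r$ small, it follows that
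\begin{equation}\label{Rbound}
|\cR|\lesssim r^{\eps-2}|u|_2+|e| .
\end{equation}
If the graph solves \eqref{flat}, then
\begin{equation}\label{ueq}
|\partial_tu-Ju|\lesssim r^{-3}|u|_2^2+r^{\eps-2}|u|_2+|e| .
\end{equation}

\begin{lemma}\label{graph}
There is $\eta>0$ with the following property. Let $r_1$ and $|t_1|$ be small. Suppose that $\dist(x,\bC)\le\eta r$ on the flattened flow in $\Omega=\{r_1/2<r<2r_1,\ |t-t_1|<r_1^2/4\}$. Then in $\Omega'=\{2r_1/3<r<3r_1/2,\ |t-t_1|<r_1^2/8\}$ the flow is either empty or a multiplicity one graph over $\bC$, with
\[
\sup_{\Omega'}|u|_m\lesssim\sup_\Omega\big(\dist(x,\bC)+r^2|e|_m\big).
\]
The same holds with both regions restricted to $t<0$.
\end{lemma}

\begin{proof}
Let $\eta,r_1,t_1\to0$ and rescale by $r_1$. The maps $\Phi_t$ converge to a rigid motion. The limit flow is supported in a connected piece of $\bC$ and has entropy less than $2$. By the constancy theorem and unit-regularity, it is empty or equal to this piece with multiplicity one. Now use (F1) and the Schauder estimates for \eqref{flat}.
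\end{proof}

The two alternatives cannot both occur on a connected region. Our regions will always be connected to an annulus $\{\eta\sqrt{-t}<r<\eta^{-1}\sqrt{-t}\}$ with $\eta$ small. The flow is not empty there, because its Gaussian density at the origin is at least $1$. So the empty alternative never occurs below.

\begin{definition}
Rescale the flattened flow parabolically by a factor $1/s$ about a point $(0,t_0)$, with $s$ and $|t_0|$ small, and with $t_0+s^2<0$ in case (U). This multiplies the bounds for $\mathcal A$ and $\mathcal B$ by $s^\eps$. We call the result an \emph{$(E,\theta)$-flow} if $s^\eps\le\theta$, the rescaled defect is $\theta E\,O_*(r^{\eps-1})$ in $Q_1$, and
\[
\dist(x,\bC)\le Er^\beta\qquad\text{on the flow in }Q_1 .
\]
A fixed rotation of $\bC$ is also allowed as the model.
\end{definition}

By Lemma \ref{graph}, there is a constant $K$ such that for small $E$ and $\theta$ an $(E,\theta)$-flow is a graph in $Q_{9/10}\cap\{r\ge K\ell\}$, where
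\[
\ell=E^{1/(1-\beta)},\qquad |u|_m\lesssim Er^\beta .
\]
Along a sequence with $(E_i,\theta_i)\to0$, a subsequence of $u_i/E_i$ converges away from the vertex to a solution of $\partial_tu=Ju$.

\subsection{An energy inequality on unstable cones}

In this subsection we assume (U). Fix a radial cutoff $\zeta$ equal to $1$ on $B_{2/3}$ and supported in $B_{3/4}$.

\begin{lemma}\label{energy}
For small $E$ and $\theta$, every $(E,\theta)$-flow satisfies
\begin{equation}\label{cacc}
\iint_{Q_{1/2}}V^2\lesssim E^2 .
\end{equation}
If $(E_i,\theta_i)\to0$ and $u_i/E_i\to u$, then $u_t\in L^2(Q_{1/2})$. Moreover $w=\zeta u$ satisfies, in the sense of distributions on $|t|<1/4$,
\begin{equation}\label{diss}
\frac{d}{dt}\Big(-\frac1n\int_{\bC}(w-rw_r)Jw\Big)\le-\int_{\bC}w_t\,Jw .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. The variational form of the equation.}
For an integrand $\Xi(x,t,\nu)$, homogeneous of degree one in $\nu$, let $H_\Xi$ be its Euler--Lagrange expression, so that $H_{|\nu|}=H$. Before rescaling, put
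\[
\psi=\exp\big(b'\cdot(\Phi-b)\big),\qquad\Psi_0=\psi\,\det(D\Phi)\,|D\Phi^{-T}\nu| .
\]
Then $\int\Psi_0$ is the weighted area of the image under $\Phi_t$. If $\hat\nu$ and $\hat H$ are the normal and the mean curvature of the image, then $H_{\Psi_0}=\psi\det(D\Phi)(\hat H+b'\cdot\hat\nu)$. Since $\partial_t\Phi-b'=O_*(r)$, the flow equation is
\[
(1+O_*(r^\eps))V=-H_{\Psi_0}-g(x,t,\nu),\qquad g=O_*(r).
\]
Extend $g(x,t,\nu_{\bC})$ from $\bC$ to a function $g_0(x,t)=O_*(r)$. The field $X=x\int_0^1\sigma^ng_0(\sigma x,t)\,d\sigma$ has divergence $g_0$. With $\Psi=\Psi_0+X\cdot\nu=|\nu|+O_*(r^\eps)$, we obtain
\begin{equation}\label{var}
H_\Psi=-(1+O_*(r^\eps))V-(g-g_0).
\end{equation}
On $\bC$ we have $g=g_0$ and $H_\Psi=(1+O_*(r^\eps))e$. After rescaling, all these $O_*$ bounds gain a factor $\theta$.

\smallskip
\textbf{Step 2. Two identities.}
Let $M^\zeta_t$ be obtained from the rescaled flow by replacing $u$ with $\zeta u$. Put
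\[
\cE(t)=\int_{M_t^\zeta\cap B_{4/5}}\Psi-\int_{\bC\cap B_{4/5}}\Psi .
\]
Let $\Xi$ be $\partial_t\Psi$ or $x\cdot\nabla_x\Psi$. Then $\Xi=\theta\,O_*(r^\eps)$. Since $\bC$ is static and invariant under dilations, $H_\Xi$ equals $\partial_tH_\Psi$ or $(1+r\partial_r)H_\Psi$ on $\bC$. So $|H_\Xi|\lesssim\theta Er^{\eps-1}$ there.

We compare the integrals of $\Xi$ over $M_t^\zeta$ and over $\bC$. In $B_{K\ell}$ we use the area bound. Outside we expand in $u$ and integrate the linear term by parts. The difference of the two integrals is bounded by a constant times
\[
\theta\ell^{n+\eps}+\theta E^2\int_0^1\big(r^{\eps-1+\beta}+r^{\eps+2\beta-2}\big)r^{n-1}dr\lesssim\theta E^2,
\]
because $2-2\beta=n+\eps/2$. Differentiating $\cE$ in time, and along dilations of $M_t^\zeta$, therefore gives
\begin{equation}\label{two}
\cE'=\int_{M_t^\zeta}H_\Psi V+O(\theta E^2),\qquad
n\cE=\int_{M_t^\zeta}H_\Psi\,x\cdot\nu+O(\theta E^2).
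\end{equation}
If $M_t^\zeta$ passes through the vertex, its curvature is $O(r^{\eps-1})$ there, so the first variation formula still applies.

\smallskip
\textbf{Step 3. Conclusion.}
On the graphical part, $|x\cdot\nu|\lesssim Er^\beta$ and $|g-g_0|\lesssim\theta Er^\beta$. These bounds also hold in $B_{K\ell}$, where $r\lesssim Er^\beta$. Hence $\|g-g_0\|_{L^2}\lesssim\theta E$, and
\begin{equation}\label{xnu}
\int_{M_t^\zeta\cap B_\eta}(x\cdot\nu)^2\lesssim E^2\eta^{2-\eps/2}.
\end{equation}
Let $I(t)$ be the integral of $V^2$ over the flow in $B_{1/2}$. Outside $B_{1/2}$ the integrands in \eqref{two} are $O(E^2)$. So \eqref{var} and \eqref{two} give
\[
\cE'\le-\tfrac12I+CE^2,\qquad|\cE|\lesssim E\sqrt I+E^2 .
\]
Multiply the first inequality by the square of a cutoff in time and integrate by parts. This proves \eqref{cacc}, and Fatou's lemma gives $u_t\in L^2$.

Finally, divide \eqref{two} by $E_i^2$. Outside $B_\eta$ the integrands converge to $-w_tJw$ and $-(w-rw_r)Jw$. By \eqref{var}, the contribution of $B_\eta$ to the first integral is at most $o(1)$. By \eqref{cacc} and \eqref{xnu}, its contribution to the second is $O(\eta^{1-\eps/4})$ in $L^2(dt)$. Letting $i\to\infty$ and then $\eta\to0$ proves \eqref{diss}.
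\end{proof}

We now interpret \eqref{diss} for radial solutions. Let $d\ge1$. Let $u$ be a radial solution of $\partial_tu=Ju$ for $t<0$ with
\begin{equation}\label{hom}
|u|\lesssim r^\beta\rho^{d-\beta},
\end{equation}
which satisfies the conclusions of Lemma \ref{energy} on a cylinder about each point $(0,t_0)$, $t_0<0$. We integrate with respect to $r^{n-1}dr$. Write $u=r^{-(n-2)/2}y(\sigma,t)$ with $\sigma=\log r$. Then
\[
y_{\sigma\sigma}+\omega^2y=r\cdot r^{n/2}u_t ,
\]
and $r^{n/2}u_t\in L^2(d\sigma)$ near $\sigma=-\infty$ for almost every $t$. Hence the limit
\[
m(t)=\frac1{2n}\lim_{\sigma\to-\infty}(y_\sigma^2+\omega^2y^2)\ \ge0
\]
exists. Since $u-ru_r=r^{-(n-2)/2}(\frac n2y-y_\sigma)$, integration in $\sigma$ gives the Pohozaev identity
\begin{equation}\label{poh}
-\frac1n\int(w-rw_r)Jw=-\frac12\int wJw-m .
\end{equation}
Next put $\tau=-\log|t|$ and $a=d+\frac{n-2}{2}$, and define
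\[
v(r,\tau)=|t|^{-d/2}u(|t|^{1/2}r,t),\qquad\hat m=|t|^{-a}m .
\]
Then $v_\tau=Jv-\frac r2v_r+\frac d2v$. The operator on the right is formally symmetric for the inner product $\langle\cdot,\cdot\rangle$ with weight $e^{-r^2/4}$. Set
\begin{equation}\label{W}
W(\tau)=-\tfrac12\langle v,v_\tau\rangle-\hat m .
\end{equation}

\begin{proposition}\label{liouville}
We have
\begin{equation}\label{mono}
W'\le-\|v_\tau\|^2-(d-1)\hat m .
\end{equation}
If $d>1$, or if $d=1$ and $W\ge0$, then $u=0$.
\end{proposition}

\begin{proof}
Consider the distributions
\[
\ff=\int w_tJw-\frac12\frac d{dt}\int wJw,\qquad
\hat\ff=\|v_\tau\|^2-\frac12\frac d{d\tau}\langle v,v_\tau\rangle .
\]
By \eqref{poh}, inequality \eqref{diss} says that $m'\ge\ff$. We claim that
\begin{equation}\label{flux}
\hat\ff=|t|^{-a}\big(|t|\,\ff+\tfrac n2m\big).
\end{equation}
Both sides are continuous under mollification of $u$ in time, because $u_t\in L^2_{\rm loc}$. So we may assume that all time derivatives of $u$ are $O(r^\beta)$ near the vertex. Put $[f,g]=\lim_{r\to0}r^{n-1}(fg_r-gf_r)$. Green's formula gives $\ff=-\frac12[u_t,u]$ and $\hat\ff=-\frac12[v_\tau,v]$. The function $v_\tau$ is the rescaling of $|t|u_t-\frac r2u_r+\frac d2u$, and
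\[
[ru_r,u]=\lim_{\sigma\to-\infty}(y_\sigma^2-yy_{\sigma\sigma})=2nm .
\]
This proves \eqref{flux}. It follows that
\[
\hat m_\tau=|t|^{1-a}m'+a\hat m\ge\hat\ff+(d-1)\hat m,
\]
which is \eqref{mono}.

By \eqref{hom}, $\|v\|$ is bounded on $\R$. By \eqref{poh}, $|W|\lesssim1+\|v_\tau\|$. So $W'\le C-cW^2$ on all of $\R$, which forces $W$ to be bounded. Hence $\|v_\tau\|^2+(d-1)\hat m$ is integrable over $\R$. If $d=1$ and $W\ge0$, then $(\|v\|^2)'=-4W-4\hat m\le-4\hat m$, so $\hat m$ is integrable in this case too.

In both cases $\|v_\tau\|+\hat m\to0$ along sequences $\tau\to\pm\infty$, and $W\to0$ along these sequences. Since $W$ is monotone, $W=0$. Thus $v_\tau=0$ and $m=0$. At $t=-1$ we now have $|y_{\sigma\sigma}+\omega^2y|\lesssim e^{2\sigma}(|y|+|y_\sigma|)$, and $(y,y_\sigma)\to0$ as $\sigma\to-\infty$. Gronwall's inequality gives $y=0$.
\end{proof}

\subsection{Non-concentration}

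\begin{proposition}\label{noncon}
In either case, consider $(E_i,\theta_i)$-flows with $(E_i,\theta_i)\to0$. If $u_i/E_i\to0$ away from the vertex, then the supremum of $r^{-\beta}\dist(x,\bC)$ over the $i$-th flow in $Q_{1/2}$ is $o(E_i)$.
\end{proposition}

\begin{proof}
\textbf{Case (M).}
We have $|\fa|\le K_1E_i$ on the flow, for a constant $K_1$. Fix $\Lambda>0$. For $-1/2\le t\le1/4$ put
\[
a(t)=4K_1E_ie^{-\Lambda(t+1/2)},\qquad\lambda=a^{1/(1-\gamma)},\qquad
\Sigma_t=\lambda\gr_{S_+}(-\lambda^\eps Zf),
\]
with $f$ from Lemma \ref{super}. If $r_1$ is small, then on $\Sigma_t\cap B_{r_1}$ we have $a/2\le\fa\le2a$ and
\[
H\approx ar^{\gamma+\eps-2},\qquad|V|\lesssim\Lambda ar^\gamma,\qquad
|\cR|\lesssim\theta_i\,ar^{\gamma+\eps-2}+\theta_iE_ir^{\eps-1}.
\]
The first estimate follows from Lemma \ref{super}, since the quadratic terms are smaller by a factor $O(r^\eps)$. The last is \eqref{Rbound} where $r\gg\lambda$, and follows directly from \eqref{flat} where $r\approx\lambda$.

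So $V+H-\cR>0$ if $r_1=r_1(\Lambda)$ is small and $i$ is large. The flow lies below $\Sigma_t$ at $t=-1/2$. It also lies below $\Sigma_t$ on $\partial B_{r_1}$, where $u_i=o(E_i)$. By (F2) it stays below. The same argument applies with $S_-$. Hence $|\fa|\le8K_1e^{-\Lambda/4}E_i$ in $Q_{1/2}$ for large $i$, and $\Lambda$ is arbitrary.

\smallskip
\textbf{Case (U).}
Suppose that $\dist(x_i,\bC)\ge cE_ir_i^\beta$ at points $(x_i,t_i)\in Q_{1/2}$ of the flows, where $r_i=|x_i|$ and $c>0$. Then $r_i\to0$. Rescale by $1/r_i$ about $(0,t_i)$. The new flows satisfy $\dist(x,\bC)\le E_i'r^\beta$ on regions which exhaust space-time, where $E_i'=E_ir_i^{\beta-1}\le1/c$. For each large $L$, estimate \eqref{cacc} at scale $L$ gives
\begin{equation}\label{static}
\iint_{Q_{L/2}}V^2\lesssim(E_i'L^{\beta-1})^2L^n=E_i'^2L^{-\eps/2}.
\end{equation}

Suppose that $E_i'\to0$. The graph functions divided by $E_i'$ converge to a nonzero solution $u'$ with $|u'|\lesssim r^\beta$. By \eqref{static} it is independent of time. The homogeneous Jacobi fields have degrees $-\frac{n-2}2\pm i\omega$, or at least $0$, or at most $2-n$. None of these has real part $\beta$, so $u'=0$. This is a contradiction.

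Otherwise $E_i'\to E'>0$ along a subsequence. The drift $\partial_t\Phi$ disappears under rescaling. By \eqref{static} and (F1), the limit Brakke flow has $H=0$. Almost every slice satisfies the hypotheses of Lemma \ref{rigid}, so the limit is the static cone. But it contains $\lim x_i/r_i\notin\bC$, again a contradiction.
\end{proof}

\section{Asymptotics of the flow at the singularity}\label{sec4}

\subsection{Convergence to the cone}

\begin{proposition}\label{first}
The model $N_t=\bC$ approximates to some degree $d>1$.
\end{proposition}

\begin{proof}
In the first two steps we consider only $t<0$. For a rotation $\bC'$ of $\bC$, let $E(s,\bC')\le1$ be the supremum of $\dist(x,\bC')\,r^{-\beta}\rho^{\beta-1}$ over the flow in $\{s/2\le\rho\le s\}$. Let $E(s)$ be the minimum over $\bC'$.

\smallskip
\textbf{Step 1. There are no $s_i\to0$ and $\delta_i\to0$ with $E_i=E(s_i)\to0$, $s_i\le E_i^2$, and}
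\begin{equation}\label{nopeak}
E(\sigma s_i)\le2\max\{\sigma,\sigma^{-1}\}^{\delta_i}E_i\qquad\text{for }E_i\le\sigma\le E_i^{-1}.
\end{equation}
Suppose there are. Rescale by $1/s_i$, and rotate so that $\bC$ is optimal at scale $1$. By Lemma \ref{graph} the flow is a graph over each optimal cone. So the optimal cones for two overlapping shells differ by at most a constant times the sum of the two values of $E$. Summing over scales, we find that a subsequence of $u_i/E_i$ converges to a solution of $\partial_tu=Ju$ for $t<0$, with
\[
|u|\lesssim(1+|\log\rho|)\,r^\beta\rho^{1-\beta}.
\]
On each shell the logarithm can be removed by subtracting a rotation field. So the mean of $u$ over $\Gamma$ satisfies \eqref{hom} with $d=1$.

Apply Lemma \ref{taylor} to $\Pi u$ on $Q_L$, with $\alpha$ slightly less than $\beta$ and $D$ slightly greater than $1$, and let $L\to\infty$. It shows that $\Pi u$ is a caloric polynomial. By the bound on $u$ it has degree one, so it is a rotation field. After a further rotation by $O(E_i)$, we may assume that $\Pi u=0$. In case (M) this gives $u=0$.

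In case (U), $u$ is radial, and we claim that $W\ge0$. Let $G=e^{-|x|^2/4}$, and let $\Sigma_i$ be the time $t$ slice of the $i$-th flow divided by $|t|^{1/2}$. By Huisken's monotonicity formula,
\[
F_i:=\int_{\Sigma_i}G-\int_{\bC}G\ \ge0 .
\]
Let $\cE_i$ be the area excess of the cut-off hypersurface $\Sigma_i^\zeta$, and put $w=\zeta v$. We omit the common factor $|\Gamma|$. By the proof of Lemma \ref{energy} and \eqref{poh}, $\cE_i/E_i^2\to-\frac12\int wJw-\hat m$ in $L^1_{\rm loc}(d\tau)$.

In $F_i-\cE_i$ the weight near the vertex is $G-1=O(r^2)$, so the non-graphical core contributes $o(E_i^2)$. For $1\le r\le E_i^{-1/2}$, \eqref{nopeak} shows that $\Sigma_i$ is a graph with $|u_i|_1\lesssim E_ir^2$. The Gaussian area beyond this radius is $o(E_i^2)$. By dominated convergence,
\[
\frac{F_i-\cE_i}{E_i^2}\to\frac12\int\Big(G\big(v_r^2-(|A|^2+\tfrac12)v^2\big)-\big(w_r^2-|A|^2w^2\big)\Big)
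=-\frac12\langle v,v_\tau\rangle+\frac12\int wJw .
\]
Thus $W=\lim F_i/E_i^2\ge0$, and Proposition \ref{liouville} gives $u=0$.

In both cases, apply Proposition \ref{noncon} on small cylinders about the points $(0,t)$ with $1/4\le|t|\le1$. It gives $E(s_i)=o(E_i)$, which is absurd.

\smallskip
\textbf{Step 2. The estimate for $t<0$.}
Tangent flows are self-similar, so (F1) gives $E(\sigma s)-E(s)\to0$ as $s\to0$, locally uniformly in $\sigma$. Hence the limit values of $E(s)$ form an interval, and this interval contains $0$ by hypothesis. If it contained positive numbers, a diagonal sequence would contradict Step 1. So $E(s)\to0$.

Lemma \ref{peak} with $a=0$ and Step 1 now show that $E(s)\lesssim s^\delta$ for some $\delta>0$. The optimal cones converge at the same rate, and their limit must be $\bC$. This proves \eqref{approx} for $t<0$ with $d=1+\delta$.

\smallskip
\textbf{Step 3. The estimate for $t\ge0$ in case (M).}
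By Step 2, unit-regularity and (F1), there is $\eta>0$ such that for small $R$ the flow is a graph near $\partial B_R$ for $|t|\le\eta R^2$, with $|u|_4\lesssim R$. At $t=0$ we have $|u|_2\lesssim R^{1+\delta}$ there. Taylor's formula in $t$ gives $|u|\lesssim R^{1+\delta}+t^2R^{-3}$ on $\partial B_R$.

Let $s^2\le\eta R^2$. By (F3), the maximum of $|\fa|$ over the flow in $\bar B_R\times[0,s^2]$ is attained on the parabolic boundary. Hence
\[
|\fa|\lesssim R^{1-\gamma}\big(R^\delta+(s/R)^4\big)
\]
there. Take $R=s^{1-\kappa}$ with $\kappa>0$ small. Since $1-\gamma<4$, we obtain $|\fa|\lesssim s^{1-\gamma+\delta'}$ for some $\delta'>0$.
\end{proof}

\subsection{Expansion to all orders}

Suppose that a model approximates to degree $d>1$ and has order greater than $d+1$. Put
\begin{equation}\label{ell}
\ell=\rho^{(d-\beta)/(1-\beta)} .
\end{equation}
By Lemma \ref{graph}, near the origin the flattened flow is a graph on $\{r\ge K\ell\}$, with $|u|_m\lesssim\ell^{1-\beta}r^\beta$.

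\begin{lemma}\label{expand}
Let $0<\kappa<1/4$ and $D=d+\kappa(d-1)/(1-\beta)$. Suppose that $D\le d+\eps$ and $D\notin\cD$. Then there is a caloric polynomial $h$, with degrees in $[d,D)$, such that
\[
|\Pi u-h|_2\lesssim\rho^{d-\beta}r^\beta(\ell/r)^\kappa\qquad\text{for }r\ge4K\ell .
\]
Where $r\approx\rho$, the right-hand side is $O(\rho^D)$.
\end{lemma}

\begin{proof}
Put $\alpha=\beta-\kappa$. Let $\chi$ be a smooth function of $r/\ell$ which vanishes for $r\le K\ell$ and equals $1$ for $r\ge2K\ell$. Its derivatives are supported where $\rho=|t|^{1/2}$. By \eqref{defect}, $|e|\lesssim\ell^{1-\beta}r^{\beta+\eps-2}$. So \eqref{ueq} gives
\[
|(\partial_t-J)(\chi u)|\lesssim\ell^{2-2\beta}r^{2\beta-3}+\ell^{1-\beta}r^{\beta+\eps-2}\qquad\text{for }r\ge K\ell .
\]
The first summand also bounds the cutoff errors, which are $O(\ell^{-1})$ on $\{r\approx\ell\}$. Since $D\le d+\eps$, we have $\rho^{\kappa+\eps}\le\ell^\kappa$. Thus both summands are bounded by a constant times
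\[
\ell^{1-\alpha}r^{\alpha-2}=r^{\alpha-2}\rho^{D-\alpha}.
\]
Apply Lemma \ref{taylor} to $\Pi(\chi u)$. Degrees less than $d$ are excluded by \eqref{approx}. The scale-invariant derivatives of the source obey the same bound, so the Schauder estimates control the derivatives of $\Pi u-h$.
\end{proof}

\begin{proposition}\label{dich}
One of the following holds.
\begin{enumerate}
\item For every $d$, some model of order greater than $d+1$ approximates to degree $d$.
\item We are in case {\rm(M)}. There are an integer $k\ge2$, numbers $c\ne0$ and $\kappa>0$, and a model of order greater than $\gamma+2k+1$, such that the flattened flow satisfies
\begin{equation}\label{outer}
|\fa|\lesssim\rho^{2k},\qquad|u-cr^\gamma P_k|_2\lesssim\rho^{2k}r^\gamma(\ell/r)^\kappa\quad\text{for }r\ge4K\ell ,
\end{equation}
where $\ell=\rho^{2k/(1-\gamma)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d$ be the supremum of all $d'$ such that some model of order greater than $d'$ approximates to degree $d'$. By Proposition \ref{first}, $d>1$. If $d=\infty$, then (1) holds by Lemma \ref{models}(1). Suppose that $d<\infty$.

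Fix a small $\kappa$. Then fix $d'\in(1,d)$ so close to $d$ that $D=d'+\kappa(d'-1)/(1-\beta)>d$. We may assume that $[d',D]\cap\cD\subset\{d\}$. Take a model which approximates to degree $d'$, and raise its order above $d+1$. By Lemma \ref{expand}, $\Pi u=h+O(\rho^D)$ where $r\approx\rho$, with $h$ zero or of degree $d$.

Use Lemma \ref{models}(2) to absorb the mean zero part of $h$ into the model, and raise the order above $d+1$ again. The new model still approximates to degree $d'$. On each region $\{r\ge\eta\rho\}$, its graph function satisfies
\begin{equation}\label{left}
\Pi u=cr^\gamma P_k+O(\rho^{d+\delta})
\end{equation}
for some $\delta>0$. Here $c=0$ unless we are in case (M) and $d=\gamma+2k$.

Let $E(s)$ be the supremum of $\dist(x,\bC)\,r^{-\beta}\rho^{\beta-1}$ over the new flattened flow in $\{s/2\le\rho\le s\}$. Put $d_1=1+\liminf_{s\to0}\log E(s)/\log s$. By the definition of $d$, we have $d'\le d_1\le d$. Take the scales $s_i$ from Lemma \ref{peak}, rescale by $1/s_i$, and divide the graph functions by $E(s_i)$. The defect is negligible by \eqref{defect}. So a subsequence converges to a solution $u_\infty$ of the linearized flow, with $|u_\infty|\lesssim r^\beta\rho^{d_1-\beta}$. By Proposition \ref{noncon}, $u_\infty\neq0$. In case (U), Lemma \ref{energy} and Proposition \ref{liouville} show that $u_\infty$ is not radial. So $\Pi u_\infty\neq0$ in both cases.

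On the other hand, \eqref{left} gives $\Pi u_\infty=0$ if $c=0$ or if $d_1<d$. Hence we are in case (M), with $c\ne0$ and $d_1=d=\gamma+2k$. Since $d>1$, we have $k\ge2$. If $s^{1-d}E(s)$ were unbounded, the last statement of Lemma \ref{peak} would again give $\Pi u_\infty=0$. So the model approximates to degree $d$ itself. Lemma \ref{expand} and \eqref{left} now give \eqref{outer}.
\end{proof}

\subsection{The neck}

In this subsection we assume alternative (2) of Proposition \ref{dich}. Put $\lambda(t)=|ct^k|^{1/(1-\gamma)}$. Then $\lambda^2/|t|\to0$, and $\lambda\approx\ell$ where $r\le|t|^{1/2}$. We consider $t\to0$ from one side. After exchanging the two sides of $\bC$ if necessary, we may assume that $ct^k>0$ there, so that $S=S_+$.

\begin{proposition}\label{neck}
The flattened flow, rescaled by $1/\lambda(t)$ about $(0,t)$, converges as $t\to0$ to the static flow $S$. The convergence is locally smooth and of multiplicity one.
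\end{proposition}

\begin{proof}
Every subsequential limit is an eternal unit-regular Brakke flow with entropy at most $\Theta$. By \eqref{outer}, it is the graph of $r^\gamma+O(r^{\gamma-\kappa})$ outside a fixed ball. So on this flow $\fa\to1$ as $r\to\infty$, uniformly in time. We claim that $\fa\equiv1$ on it.

If not, the supremum or the infimum of $\fa$ is a number $a\ne1$. After passing to a limit of time translates, we may assume that it is attained at a point $(x_1,0)$. If $x_1\ne0$, then (F3) shows that the time zero slice contains the connected set $S_a\setminus\{0\}$. This contradicts the behavior at infinity.

Suppose that $x_1=0$. Then $a=0$, and a tangent flow at $(0,0)$ is given by a varifold $\Sigma\subset\{\fa\ge0\}$ which is stationary for the Gaussian area. The supports of any two such varifolds intersect, by the Frankel property for shrinkers \cite{CCMS}. Their intersection cannot be $\mathcal H^{n-2}$-null, by Ilmanen's maximum principle \cite{Il96}. So $\Sigma$ touches $\bC$ at a regular point. By the maximum principle of Solomon and White \cite{SoW}, $\Sigma\supset\bC$. The density of the flow at $(0,0)$ is therefore at least its entropy. By the equality case of the monotonicity formula, the flow is self-similar for $t<0$. This is incompatible with $\fa\to1$ at infinity.

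So the limit is supported in $S$. As in Lemma \ref{graph}, it equals $S$ with multiplicity one, and (F1) gives smooth convergence.
\end{proof}

\begin{proposition}\label{speed}
Near the origin, the normal velocity of the flattened flow satisfies $|V|\lesssim\rho^{2k-2}r^\gamma$. Moreover, $V/\lambda'\to Z$ locally uniformly in the variable $\xi=x/\lambda(t)$.
\end{proposition}

\begin{proof}
Put $\rho_1=|t|^{1/2+\vartheta}$, with $\vartheta>0$ so small that $(\lambda/\rho_1)^\kappa\le|t|^{4\vartheta}$ for small $|t|$. For $r\ge\rho_1/2$ the bound on $V$ follows from \eqref{outer}.

By Proposition \ref{neck} and \eqref{outer}, for $|\xi|\le\rho_1/\lambda$ the flow has the form $\lambda(t)\gr_Sw(\cdot,t)$. Here $|w|_2\lesssim|\xi|^\gamma$, and $|w|_2/|\xi|\to0$ uniformly as $t\to0$; these norms involve only derivatives in $\xi$. We have
\begin{equation}\label{Vw}
V=\frac{\lambda'}{\lambda}\,x\cdot\nu+\lambda w_t\,\nu_S\cdot\nu .
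\end{equation}
It therefore suffices to prove that, for some $\delta>0$,
\begin{equation}\label{wt}
|w_t|\lesssim|t|^{\delta-1}|\xi|^\gamma .
\end{equation}

On $\{r\approx\rho_1\}$, \eqref{outer} shows that both $V$ and $(\lambda'/\lambda)\,x\cdot\nu$ equal $ckt^{k-1}r^\gamma(1+O(|t|^{2\vartheta}))$. Hence $|w_t|\lesssim|t|^{2\vartheta-1}|\xi|^\gamma$ on the boundary $|\xi|=\rho_1/\lambda$.

By \eqref{flat} and \eqref{Vw}, the equation for $w$ is
\[
\lambda^2w_t=-\frac{H(\gr_Sw)}{\nu_S\cdot\nu}+\mathcal G,\qquad
\mathcal G=\frac{\lambda\cR-\lambda\lambda'(\xi+w\nu_S)\cdot\nu}{\nu_S\cdot\nu}.
\]
The first term on the right has no explicit dependence on $t$, and its linearization at $w=0$ is $J_S$. Choose $\delta\in(0,\vartheta)$ such that $r^\eps+r^2/|t|\lesssim|t|^{2\delta}$ for $r\le\rho_1$. The derivatives of $\mathcal G$ with respect to $(w,|\xi|\nabla w,|\xi|^2\nabla^2w)$ are then $O(|t|^{2\delta}|\xi|^{-2})$. By \eqref{Rbound} and \eqref{defect}, $|\mathcal G|\lesssim|t|^{2\delta}|\xi|^{\gamma-2}$. The same bound holds for the explicit derivative $t\partial_t\mathcal G$. Indeed, at fixed $\xi$ the operator $t\partial_t$ acts on the coefficients as $t\partial_t+\frac{k}{1-\gamma}x\cdot\nabla_x$, and this preserves the bounds in \eqref{defect} and \eqref{flat}.

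Differentiating the equation in $t$, we obtain
\[
|(\lambda^2\partial_t-J_S-\mathcal P)w_t|\lesssim|t|^{2\delta-1}|\xi|^{\gamma-2},
\]
where $\mathcal P$ is a second order operator with $|\mathcal P\phi|\le o(1)|\xi|^{-2}|\phi|_2$. Take $Y$ from Lemma \ref{super}, with $\eta$ so small that $(\rho_1/\lambda)^\eta\le|t|^{-\delta}$. Note that $\lambda^2/|t|=o(|\xi|^{-2})$. So for each fixed $L\in\R$ and small $|t|$,
\[
(\lambda^2\partial_t-J_S-\mathcal P)(|t|^{-L}Y)\ge\tfrac12c_\eta|t|^{-L}|\xi|^{-2}Y .
\]
For large $K_2$, the function $K_2|t|^{\delta-1}Y$ therefore dominates the source and the boundary values. For $t<0$ we start at a fixed time, enlarge $K_2$, and obtain \eqref{wt} from the maximum principle. For $t>0$, the equation gives the crude bound $|w_t|\lesssim\lambda^{-2}|\xi|^{\gamma-2}$. We add $\eta_1t^{-L}Y$ to the barrier, with $L$ large, so that it dominates $|w_t|$ as $t\searrow0$. Letting $\eta_1\to0$ gives \eqref{wt}.
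\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that alternative (1) of Proposition \ref{dich} holds. Fix $d$, and let $\ell$ be as in \eqref{ell}. For $t<0$ small and $K_3$ large, $M_t$ is $C^2$-close, in the scale-invariant sense, to a cone congruent to $\bC$ on
\[
K_3\ell\le|x-b(t)|\le\tfrac12|t|^{1/2},\qquad\ell=|t|^{(d-\beta)/(2-2\beta)}.
\]
At the inner edge $|A|\approx\ell^{-1}$. Since $d$ is arbitrary, the singularity has infinite order.

In case (U) this is the only alternative. Since $\bC$ is then unstable, its second variation is negative on some function supported in a fixed annulus $\{1<r<\Lambda\}$. Rescaled copies with disjoint supports can be transplanted to $M_t$. They give
\[
\operatorname{index}(M_t)\ge\frac{d-1}{(2-2\beta)\log\Lambda}\,\big|\log|t|\big|-C_d .
\]
Since $d$ is arbitrary, this proves (II).

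Under the hypotheses of (I), alternative (2) holds. The flow is smooth for $r\ge K\ell$, $r>0$, by Lemma \ref{graph}. It is smooth for $r\le K\ell$ and small $t\ne0$ by Proposition \ref{neck}. This proves (1).

We have $\lambda^{-1}(\Phi_t(\lambda\xi)-b(t))\to\xi$, smoothly for $\xi\neq0$. Also $|A|\lesssim1/r$ for $r\ge K\ell$. So Proposition \ref{neck} gives (2).

The mean curvature of $M_t$ equals $-(1+O(r^\eps))V+O(1)$. By Proposition \ref{speed}, $|V|\lesssim r^{2k-2+\gamma}\lesssim1$ for $r\ge|t|^{1/2}$, and $|V|\lesssim|\lambda'||\xi|^\gamma$ for $r\le|t|^{1/2}$. Together with $V/\lambda'\to Z$, this gives the formula in (3). The function $\lambda'$ is bounded exactly when $k\ge1-\gamma$. Since $2<1-\gamma\le3$, this means $k\ge3$.

Finally, if $r_0$ and $|t|$ are small, then $M_t\cap B_{r_0}$ is as close as we wish to $b(t)+\lambda S$ in the scale-invariant $C^2$ sense. Transplant the function $Y$ of Lemma \ref{super} to $M_t$. For some $\eta_0>0$ it satisfies $\Delta Y+(1+\eta_0)|A|^2Y<0$. Hence
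\begin{equation}\label{stable}
(1+\eta_0)\int_{M_t}|A|^2\phi^2\le\int_{M_t}|\nabla\phi|^2\qquad\text{for }\phi\in C^1_c(B_{r_0}),
\end{equation}
which proves (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
No singularity at time $T$ has infinite order. So $n\ge7$ by (II), and (I) applies at every singular point. These points are isolated and form a compact set, so there are finitely many. By (I)(1) and unit-regularity, the flow is smooth on $(T,T+\delta)$.

Let $M_t'$ be the part of $M_t$ outside small balls about the singular points. Its geometry is uniformly bounded. By \eqref{stable} and a cutoff,
\[
\int_{M_t}\big(|\nabla\phi|^2-|A|^2\phi^2\big)\ge c\int_{M_t'}|\nabla\phi|^2-C\int_{M_t'}\phi^2 .
\]
So the index is at most the number of Neumann eigenvalues of $M_t'$ below $C/c$, which is bounded.
\end{proof}

\appendix

\section{Rigidity and the linear expansion}\label{secA}

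\begin{proof}[Proof of Lemma \ref{rigid}]
We use moving planes in the form given by Haslhofer, Hershkovits and White \cite{HHW}. The area ratios of $K$ are at most $\Theta<2$. Triple junctions do not occur among its iterated tangent cones, since these have no boundary mod $2$ \cite{Wh09}. So $K$ is \emph{tame}: each tangent cone is smooth with multiplicity one outside an $\mathcal H^{n-1}$-null set.

The Hopf lemma of \cite{HHW} states the following. Suppose that two tame stationary varifolds pass through a point on the boundary of an open half-space, and that their regular parts are disjoint in the half-space. Suppose that neither has the boundary plane as tangent cone at this point. Then both are smooth there, with distinct tangent planes.

\smallskip
\textit{Step 1: Behavior at infinity.}
Let $F=q|x'|^2-p|x''|^2$. Since $|u|_1\to0$, outside a compact set we have $K=\{F=G\}$, where $G\in C^1(\R^{n+1})$ and $\nabla G\to0$ at infinity. Fix a unit vector $\mathbf e\in\R^{p+1}\times\{0\}$. For $s>0$, let $K_s=K\cap\{x\cdot\mathbf e>s\}$, and let $*$ denote reflection in $\{x\cdot\mathbf e=s\}$. For $x\in K_s$,
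\[
F(x)-F(x^*)=2qs|x-x^*|,\qquad|G(x)-G(x^*)|\le o(1)|x-x^*|\quad\text{as }|x|\to\infty .
\]
Moreover $F-G$ vanishes on $K$ outside a compact set and is bounded on the rest of $K$. So for each $s_0>0$ there is $R$ such that, if $s\ge s_0$ and $x\in K_s\setminus B_R$, then $x^*\notin K$. We may also assume that $\mathbf e$ is transverse to $K$ on $\{x\cdot\mathbf e\ge s_0\}\setminus B_R$.

\smallskip
\textit{Step 2: Moving the plane.}
Call $s$ \emph{good} if $K_s^*\cap K=\emptyset$ and $K$ is smooth and transverse to $\mathbf e$ on $\{x\cdot\mathbf e\ge s\}$. Large $s$ are good. By Step 1 and compactness, the set of good $s>0$ is open. Suppose that $s>0$ and that all larger numbers are good.

Near any of its points, $K_s^*$ has a one-sided neighborhood swept out by the $K^*_{s'}$ with $s'>s$. This neighborhood is disjoint from $K$. By \cite{SoW}, if $K$ meets $K_s^*$, then it contains a component of $K_s^*$. These components are unbounded, by the maximum principle for $x\cdot\mathbf e$. This contradicts Step 1, so $K_s^*\cap K=\emptyset$.

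Consider a point of $K\cap\{x\cdot\mathbf e=s\}$. If the plane is a tangent cone there, apply Allard's theorem. Otherwise apply the Hopf lemma to $K$ and its reflection. In both cases $K$ is smooth and transverse to $\mathbf e$ at this point. So $s$ is good, and hence every $s>0$ is good.

\smallskip
\textit{Step 3: Conclusion.}
The same holds for every unit vector $\mathbf e$ in either factor. So $K$ is smooth away from the origin. Moreover, two distinct points of $K$ on a line parallel to $\mathbf e$ are mirror images in $\{x\cdot\mathbf e=0\}$. If $x\in K$ is far out and $\mathbf e$ is uniformly transverse to $\bC$ near $x$, then the line through $x$ does meet $K$ a second time. It follows that the end of $K$ is invariant under $O(p+1)\times O(q+1)$.

Write $u=r^{-(n-2)/2}y(\log r)$. The minimal surface equation gives
\[
|y''+\omega^2y|\lesssim r^{\beta-1}(|y|+|y'|).
\]
By Gronwall's inequality, $y'^2+\omega^2y^2$ has a positive limit at infinity unless $y=0$. Since $|y|+|y'|\lesssim r^{-\eps/4}$, we get $u=0$. By unique continuation $K\supset\bC$. The first variation formula shows that $K$ and $\bC$ have the same area in large balls, so $K=\bC$.
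\end{proof}

\begin{proof}[Proof of Lemma \ref{taylor}]
Let $\|v\|(r,t)$ be the norm of $v$ in $L^2(\Gamma)$, and put
\[
J_j=\partial_r^2+\tfrac{n-1}r\partial_r-\mu_jr^{-2}.
\]
If $v$ contains only modes of index at least $j$, then $(\partial_t-J_j)\|v\|\le\|(\partial_t-J)v\|$ weakly. By the choice of $\alpha$, $J_{j_0}r^\alpha$ is a negative multiple of $r^{\alpha-2}$. The same is true for slightly smaller exponents. So the maximum principle holds for functions which are $O(r^\alpha)$ at the vertex.

Suppose first that $\partial_tv=Jv$ and $\|v\|\le r^\alpha$ in $Q_1$. Let $D'$ be the least element of $\cD$ above $D$. If $v_j$ is a component in the $j$-th eigenspace, then $r^{-\gamma_j}v_j$ solves the radial heat equation in dimension $N=n+2\gamma_j>2$ and is $o(r^{2-N})$. By the representation with the Bessel heat kernel, it is a smooth function of $(r^2,t)$, with interior estimates. The homogeneous parts of its Taylor series are multiples of the $P_{j,k}$. Let $j_1$ be the first index with $\gamma_{j_1}\ge D'$. Comparison with a solution for $J_{j_1}$ bounds the sum of all modes $j\ge j_1$ by $Cr^{D'}$. So there is a caloric polynomial $h$ with degrees less than $D$ and
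\[
\|v-h\|\lesssim r^\alpha\rho^{D'-\alpha}\qquad\text{in }Q_{1/2}.
\]

In general, let $\phi(s)$ be the infimum of $\sup_{Q_s}r^{-\alpha}\|v-h\|$ over caloric polynomials $h$ with degrees less than $D$. Solve the inhomogeneous equation in $Q_s$ with zero data on the parabolic boundary. The barrier $r^\alpha$ bounds the norm of this solution by $Cs^{D-\alpha}r^\alpha$. Applying the homogeneous estimate to the remainder, we obtain
\[
\phi(\sigma s)\le C\sigma^{D'-\alpha}\phi(s)+Cs^{D-\alpha}\qquad\text{for }0<\sigma\le\tfrac12 .
\]
Since $D'>D$, iteration gives $\phi(s)\lesssim s^{D-\alpha}$. Between the scales $s$ and $s/2$, the coefficients of degree $d<D$ of the optimal $h$ change by $O(s^{D-d})$. So they converge, and the limit satisfies $\|v-h\|\lesssim r^\alpha\rho^{D-\alpha}$. Interior estimates on parabolic annuli give the pointwise bound.
\end{proof}

\end{document}
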